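# Optimal high-frequency bounds for impedance problems on arbitrary Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the optimal, frequency-independent stability estimate for the Helmholtz, Maxwell and elastic impedance problems on every bounded Lipschitz domain. The coefficients may be anisotropic and only $C^1$, provided they are nontrapping, and the impedance need only be bounded, measurable and uniformly positive. The corresponding time-dependent problems decay exponentially. The main step shows that a semiclassical defect measure passes freely through a Lipschitz boundary on which the Cauchy data tend to zero.

## 1. Introduction

### 1.1 The problem and previous results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz domain, with boundary $\Gamma$, outer normal $n$ and surface measure $\sigma$. We write $\|\cdot\|$ and $\|\cdot\|_\Gamma$ for the volume and surface $L^2$ norms. The interior impedance problem is
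$$-\Delta u-k^2u=f\ \text{ in }\Omega,\qquad \partial_nu-iku=g\ \text{ on }\Gamma .$$
It is the standard model problem in the numerical analysis of high-frequency waves. The basic question is whether
$$\|\nabla u\|+k\|u\|\le C\big(\|f\|+\|g\|_\Gamma\big)\tag{1.1}$$
holds with $C$ independent of $k\ge k_0$. The best previous results that I know are as follows.

* **Helmholtz.** Estimate (1.1) holds if $\Omega$ is star-shaped with respect to a ball (Melenk [Me], Cummings–Feng [CF]). It also holds if $\Omega$ is $C^\infty$ (Baskin–Spence–Wunsch [BSW], using Bardos–Lebeau–Rauch [BLR]). For general Lipschitz domains, Spence [Sp], improving [EM], obtained the right-hand side $C(k\|f\|+k^{1/2}\|g\|_\Gamma)$. For piecewise smooth domains he obtained $C(k^{3/4}\|f\|+k^{1/4}\|g\|_\Gamma)$.
* **Maxwell.** The optimal bound is known under star-shapedness assumptions [HMP, CMS]. For smooth domains that are not star-shaped, see [Ph] for exponential decay and [MS] for frequency-explicit bounds. On Lipschitz domains, [SW] proves semi-uniform stability, which gives no decay rate.
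* **Elasticity.** On Lipschitz domains, Brown–Gallistl [BG] obtained $C(k\|f\|+k^{1/2}\|g\|_\Gamma)$. Optimal bounds are known under geometric restrictions [CN].

We remove the loss on every Lipschitz domain, for all three equations.

### 1.2 Setting

Let $B(\xi)=\sum_j\xi_jB_j$ be a real rectangular matrix whose rank is a positive constant on $\mathbb R^d\setminus0$. Write $Bu=\sum B_j\partial_ju$ and $B^Tq=\sum B_j^T\partial_jq$.

Let $\rho,\kappa$ be real symmetric positive definite matrix functions, $C^1$ on $\mathbb R^d$ and constant outside a compact set. Let $\vartheta\in L^\infty(\Gamma)$ be a real symmetric, uniformly positive definite matrix function.

Let $V$ consist of the $u\in L^2(\Omega)$ with $Bu\in L^2(\Omega)$ for which there is $\gamma u\in L^2(\Gamma)$ satisfying
$$\langle Bu,\psi\rangle+\langle u,B^T\psi\rangle=\langle\gamma u,\psi\rangle_\Gamma\qquad(\psi\in H^1(\Omega)).\tag{1.2}$$
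This is a Hilbert space under $(\|u\|^2+\|Bu\|^2+\|\gamma u\|_\Gamma^2)^{1/2}$. It contains $H^1(\Omega)$, on which $\gamma u=B(n)u$. Put $\|u\|_k=\|Bu\|+|k|\|u\|$ and
$$\Phi_k(u,\varphi)=\langle\kappa Bu,B\varphi\rangle-k^2\langle\rho u,\varphi\rangle-ik\langle\vartheta\gamma u,\gamma\varphi\rangle_\Gamma .$$
The impedance problem is to find $u\in V$ with
$$\Phi_k(u,\varphi)=\langle f,\varphi\rangle+\langle g,\gamma\varphi\rangle_\Gamma\qquad(\varphi\in V).\tag{1.3}$$

| $B$ | Equation | $V$ |
|---|---|---|
| $\nabla$ | Helmholtz | $H^1(\Omega)$ |
| $\operatorname{curl}$, $d=3$ | Maxwell, with permittivity $\rho$ and permeability $\kappa^{-1}$ | $\{u\in H(\operatorname{curl}):n\times u\in L^2(\Gamma)\}$ |
| symmetric gradient | Elasticity, with stiffness tensor $\kappa$ | $H^1(\Omega)^d$, by Korn's inequality |

Let $\ell(x,\xi)=B(\xi)^T\kappa(x)B(\xi)-\rho(x)$. For scalar $a$, let $\{\ell,a\}=\partial_\xi\ell\cdot\partial_xa-\partial_x\ell\cdot\partial_\xi a$. We use two hypotheses on the medium.

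**(NT) Nontrapping.** There is a real $a\in C^1(\mathbb R^{2d})$ such that $\{\ell,a\}(x,\xi)$ is positive definite on $\ker\ell(x,\xi)$ for all $x\in\overline\Omega$ and $\xi\in\mathbb R^d$.

**(UC) Unique continuation.** If $k>0$, $u$ and $Bu$ belong to $L^2(\mathbb R^d)$, $u=0$ outside $\Omega$, and $-B^T\kappa Bu=k^2\rho u$ in $\mathbb R^d$, then $u=0$.

*Both hypotheses hold for every $\Omega$ when $\rho$ and $\kappa$ are constant.* For the Helmholtz equation with variable coefficients, both hold if all rays leave $\overline\Omega$ in a uniform time. These facts are proved in §4.2.

### 1.3 Results

**Theorem 1.** Assume (NT) and (UC), and let $k_0>0$. For real $k$ with $|k|\ge k_0$, $f\in L^2(\Omega)$ and $g\in L^2(\Gamma)$, problem (1.3) has a unique solution, and
$$\|u\|_k+|k|\|\gamma u\|_\Gamma\le C\big(\|f\|+\|g\|_\Gamma\big).\tag{1.4}$$
The inf-sup constant of $\Phi_k$ in the norm $\|u\|_k+|k|^{1/2}\|\gamma u\|_\Gamma$ is at least $c/|k|$. The constants $C,c>0$ do not depend on $k$.

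In particular, **(1.1) holds on every bounded Lipschitz domain.**

The powers of $k$ in (1.4) are optimal. For constant coefficients, take $0\ne u_0\in\ker\ell(\xi)$. The plane wave $e^{ikx\cdot\xi}u_0$ has $f=0$ and $g=O(k)$. Its product with an interior cutoff has $g=0$ and $f=O(k)$. In both cases $\|u\|_k\asymp k$.

The corresponding evolution problem is
$$\rho\,\partial_tv+B^Tq=0,\quad \partial_tq+\kappa Bv=0\ \text{ in }\Omega,\qquad B(n)^T(q-\vartheta\gamma v)=0\ \text{ on }\Gamma .\tag{1.5}$$
Its energy is $\mathcal E=\langle\rho v,v\rangle+\langle\kappa^{-1}q,q\rangle$. Put
$$\mathcal H_0=\{(v,q):\ \rho v\in B^TH^1(\Omega),\ \kappa^{-1}q\in BH^1(\Omega)\}.$$

**Theorem 2.** In each of the three examples, assume (NT) and (UC). There are $C,\delta>0$ such that $\mathcal E(t)\le Ce^{-\delta t}\mathcal E(0)$ for all initial data in $\mathcal H_0$.

For acoustic and elastic waves $y$, take $(v,q)=(\partial_ty,-\kappa By)$. Then $\mathcal H_0$ contains all finite-energy data. For Maxwell's equations, membership of $\mathcal H_0$ means that both inductions are divergence free and have zero flux through each component of $\Gamma$. In all cases the orthogonal complement of $\mathcal H_0$ consists of stationary states.

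We also treat damping on part of the boundary, for $B=\nabla$, $\rho=1$, $\kappa=I$. Let $\Gamma_1\subset\Gamma$ be nonempty and relatively open, and put
$$V_0=\{u\in H^1(\Omega):u=0\text{ a.e. on }\Gamma\setminus\Gamma_1\},\qquad \mathcal D=\{v\in H_0^1(\Omega):\Delta v\in L^2(\Omega)\}.$$
Say that $S\subset\Gamma$ *observes* if, for all large $k$,
$$\|v\|_k\le C\big(\|(\Delta+k^2)v\|+\|\partial_nv\|_{L^2(S)}\big)\qquad(v\in\mathcal D).\tag{1.6}$$

**Theorem 3.** If a compact subset of $\Gamma_1$ observes, then Theorems 1 and 2 hold with $V_0$ in place of $V$ and $\mathcal H_0=L^2(\Omega)\times\nabla V_0$. This applies in particular if, for some $x_0$, one has $(x-x_0)\cdot n\le0$ a.e. outside a compact subset of $\Gamma_1$. Conversely, if (1.4) holds on $V_0$, then $\Gamma_1$ observes.

No condition is imposed on the shape of $\Gamma_1$ or on the regularity of its interface with the Dirichlet part. Compare [KZ, LT, CR], which concern smoother domains.

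**Corollary 4.** Let $d\in\{2,3\}$ and let $\mathbb R^d\setminus\overline\Omega$ be connected. Let $A_k'=\frac12I+D_k'-ikS_k$ be the standard combined-field boundary integral operator, and $\Lambda_k$ the outgoing exterior Dirichlet-to-Neumann map. Give $H^1_k(\Gamma)$ the norm $\|\nabla_\Gamma\phi\|_\Gamma+k\|\phi\|_\Gamma$. Then for $k\ge k_0$,
$$\|(A_k')^{-1}\|_{L^2(\Gamma)\to L^2(\Gamma)}\le C\big(1+\|\Lambda_k\|_{H^1_k(\Gamma)\to L^2(\Gamma)}\big).$$
In particular, the inverse is uniformly bounded for nontrapping polygons (in the sense of [BSW]) and for all star-shaped Lipschitz obstacles.

The previous general bounds for these two classes grow with $k$ [Sp, CSGS].

### 1.4 Method

We follow the strategy of Galkowski, Lafontaine and Spence [GLS, §§2, 4], which builds on [Mi, Bu]. One extends the solution by zero and takes its defect measure. A commutator identity expresses the failure of flow invariance in terms of boundary data, and the absorbing condition controls those data.

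In [GLS], the boundary terms are identified using normal coordinates and a tangential pseudodifferential calculus. Neither is available on a Lipschitz boundary. Estimating these terms by the trace inequality loses a factor $k^{1/2}$.

The new device is a pair of Fourier multipliers that agree near the characteristic set but have kernels supported in opposite cones. The first produces functions that vanish on $\Gamma$. The second moves boundary sources out of $\Omega$. Their difference is supported where the equation is elliptic, and this recovers exactly the lost factor. The one-dimensional kernel we use is a variant of the one in Stein's extension operator [St, Ch. VI].

## 2. Tools

In §§2–3, functions on $\Omega$ are extended by zero and derivatives are taken in $\mathbb R^d$. We write $D=-i\partial$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and $\mathcal S$ is the Schwartz class.

Let $A(\xi)=\sum\xi_jA_j$ be Hermitian, with constant rank on $\mathbb R^d\setminus0$. Its Moore–Penrose inverse $A(\xi)^+$ is then smooth away from $0$, odd, and homogeneous of degree $-1$. Let $M(x)$ be Hermitian positive definite, $C^1$, and constant outside a compact set. Put
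$$p(x,\xi)=A(\xi)-M(x),\qquad P=A(hD)-M,\qquad 0<h\le1 .$$

### 2.1 Standard facts

The trace inequality and its dual read
$$\|v\|_\Gamma\le Ch^{-1/2}\|\langle hD\rangle v\|,\qquad\|\langle hD\rangle^{-1}(g\sigma)\|\le Ch^{-1/2}\|g\|_\Gamma.\tag{2.1}$$

Let $b=\widehat K\in\mathcal S$ be scalar, and let $c$ be bounded with bounded, uniformly continuous gradient. Then
$$[b(hD),c]v(x)=\int K(y)\big(c(x-hy)-c(x)\big)v(x-hy)\,dy .$$
Taylor's formula gives
$$\tfrac ih[b(hD),c]=\sum_j(\partial_jc)\,(\partial_jb)(hD)+o(1)_{L^2\to L^2}.\tag{2.2}$$

Let $w$ be a bounded sequence in $L^2(\Omega)$, indexed by $h\to0$. Along a subsequence it has a *defect measure* $\mu$ [GMMP]. This is a finite, positive semidefinite matrix-valued measure on $\overline\Omega\times\mathbb R^d$ such that
$$\langle c\,b(hD)w,w\rangle\to\int b(\xi)\operatorname{tr}\big(c(x)\,d\mu\big)\tag{2.3}$$
for every continuous matrix function $c$ and scalar $b\in\mathcal S$.

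Finally, we use the Coifman–McIntosh–Meyer theorem in the following form ([CMM]; see [Da, Part II]). Suppose $\mathcal K$ is odd and $|\partial^\alpha\mathcal K(x)|\le C_\alpha|x|^{1-d-|\alpha|}$ for all $\alpha$. Then the truncated integral operators with kernel $\mathcal K(x-y)$ are bounded on $L^2(\Gamma)$, with a bound depending only on $\Gamma$ and the $C_\alpha$.

### 2.2 Large frequencies

**Lemma 5.** There are $R,C$, independent of $h$, such that $p(x,\xi)$ is invertible for $|\xi|\ge R$, and $\|z\|\le C\|Pz\|$ for all $z\in H^1(\mathbb R^d)$ with $\widehat z$ supported in $\{|h\xi|\ge R\}$.

*Proof.* Write $z=z_0+z_1$, where $\widehat z_0(\xi)$ is the orthogonal projection of $\widehat z(\xi)$ onto $\ker A(\xi)$. Since $|A(\xi)^+|\le C/|\xi|$,
$$\|z_1\|\le CR^{-1}\|A(hD)z\|\le CR^{-1}(\|Pz\|+\|z\|).$$
Since $A(hD)z_0=0$, we have $\langle Mz_0,z_0\rangle=-\langle Pz,z_0\rangle-\langle Mz_1,z_0\rangle$. Hence $\|z_0\|\le C(\|Pz\|+\|z_1\|)$. Combine the two estimates and take $R$ large. The same computation for a single vector shows that $p(x,\xi)$ is injective. ∎

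Fix this $R$ from now on.

### 2.3 Multipliers supported in opposite cones

**Lemma 6.** Let $\mathcal C$ be a closed convex cone with nonempty interior. There are $K_\pm\in\mathcal S(\mathbb R^d)$, supported in $\pm\mathcal C$, whose Fourier transforms $m_\pm$ satisfy
$$m_\pm(0)=1,\qquad m_+(\xi)=m_-(\xi)>0\quad\text{for }|\xi|\le R .$$

*Proof.* For $\operatorname{Im}t\ge0$, $t\neq0$, put $z=-it$ and
$$Q(t)=-i\exp\big(-z-z^{1/2}-z^{-1/2}\big),$$
using the principal square root. This function is holomorphic in the upper half-plane. Since $|\arg z^{1/2}|\le\pi/4$, for real $\tau\le1$ we have
$$|e^{-i\tau t}Q(t)|\le\exp\big(-(|t|^{1/2}+|t|^{-1/2})/\sqrt2\big).$$
On $\mathbb R$, $Q$ is Schwartz and vanishes to infinite order at $0$. Rotating each real half-line onto the positive imaginary axis gives, for $\tau\le1$,
$$\int_0^\infty e^{-i\tau t}Q\,dt=-\int_{-\infty}^0e^{-i\tau t}Q\,dt=G(\tau):=\int_0^\infty e^{-(1-\tau)s-\sqrt s-1/\sqrt s}\,ds>0 .$$
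So the functions $J_\pm=\pm G(0)^{-1}\mathbf 1_{\{\pm t>0\}}Q$ are Schwartz, and $\widehat J_+=\widehat J_-=G/G(0)$ on $(-\infty,1]$.

Choose a basis $e_1,\dots,e_d\in\mathcal C$ with $|e_j|\le1/R$, and set $m_\pm(\xi)=\prod_j\widehat J_\pm(e_j\cdot\xi)$. Then $K_\pm$ is the push-forward of $\prod_jJ_\pm(t_j)\,dt$ under $t\mapsto\sum t_je_j$, so it is supported in $\pm\mathcal C$. ∎

A *patch* is an open ball $U$, together with a cone $\mathcal C$ as in Lemma 6, such that
$$x-y\notin\mathcal C\qquad\text{for all }x\in\Gamma\cap U,\ y\in\Omega\cap U.$$
Every point of $\mathbb R^d$ lies in arbitrarily small patches. Away from $\Gamma$ the condition is vacuous. Where $\Omega$ is given by $x_d>\phi(x')$ with $\phi$ $L$-Lipschitz, take $\mathcal C=\{y_d\ge L|y'|\}$.

Given a patch and a multi-index $\alpha$, let $b_\pm(\xi)=\xi^\alpha m_\pm(\xi)$. The kernel of $b_\pm(hD)$ is supported in $\pm\mathcal C$. Hence, for $z\in L^2(\Omega\cap U)$ and $g\in L^2(\Gamma\cap U)$,
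$$b_+(hD)z=0\ \text{ on }\Gamma\cap U,\qquad b_-(hD)(g\sigma)=0\ \text{ in }\Omega\cap U.\tag{2.4}$$

### 2.4 Scales below the wavelength

The next lemma is needed because $A(D)$ is not elliptic.

**Lemma 7.** Let $U$ be a patch. Suppose $z\in L^2(\Omega\cap U)$ satisfies $A(D)z=F+g\sigma$, with $F\in L^2(\mathbb R^d)$ and $g\in L^2(\Gamma\cap U)$. Then for $0<r\le1$,
$$\big|\langle F,z\rangle-\langle m_-(rD)F,z\rangle\big|\le C\big(r\|F\|^2+\|g\|_\Gamma^2\big).$$

*Proof.* Let $0<s<r$ and $Y=F+g\sigma$. By (2.4), together with $\widehat Y=A\widehat z$ and $AA^+A=A$,
$$\big\langle(m_-(sD)-m_-(rD))F,z\big\rangle=\big\langle(m_-(sD)-m_-(rD))Y,z\big\rangle=(2\pi)^{-d}\!\int E\widehat Y\cdot\overline{\widehat Y}\,d\xi,$$
where $E(\xi)=(m_-(s\xi)-m_-(r\xi))A(\xi)^+$. We bound this integral uniformly in $s$.

We have $|E(\xi)|\le Cr\langle r\xi\rangle^{-1}$. So the term quadratic in $F$ is at most $Cr\|F\|^2$. By (2.1), the mixed terms are at most $Cr^{1/2}\|F\|\|g\|_\Gamma$.

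For the term quadratic in $g$, choose an even $\chi\in C_c^\infty$ equal to $1$ near $0$. Put $e=(m_--\chi)A^+$. Since $m_-(0)=1$, we have $|e(\xi)|\le C\langle\xi\rangle^{-2}$. Moreover
$$E(\xi)=s\,e(s\xi)-r\,e(r\xi)+E_0(\xi),\qquad E_0(\xi)=(\chi(s\xi)-\chi(r\xi))A(\xi)^+ .$$
By (2.1), the first two terms contribute at most $C\|g\|_\Gamma^2$.

The symbol $E_0\in C_c^\infty(\mathbb R^d\setminus0)$ is odd, and $|\partial^\alpha E_0|\le C_\alpha|\xi|^{-1-|\alpha|}$ uniformly in $r,s$. Its inverse Fourier transform $\mathcal K$ is odd and Schwartz. A dyadic decomposition gives
$$|\partial^\alpha\mathcal K(x)|\le C_\alpha\sum_{j\in\mathbb Z}2^{j(d-1+|\alpha|)}(1+2^j|x|)^{-d-|\alpha|}\le C_\alpha'|x|^{1-d-|\alpha|}.$$
By the Coifman–McIntosh–Meyer theorem, $E_0$ also contributes at most $C\|g\|_\Gamma^2$.

Finally let $s\to0$, so that $m_-(sD)F\to F$ in $L^2$. ∎

## 3. Transport through a Lipschitz boundary

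**Theorem 8.** Let $O\subset\mathbb R^d$ be open. Let $w$ be a bounded sequence in $L^2(\Omega)$, indexed by $h\to0$, with defect measure $\mu$. Suppose that
$$Pw=h(f+g\sigma)\ \text{ in }O,\qquad\|f\|+\|g\|_\Gamma\to0 .$$
Then:

(a) $p\mu=0$ on $O\times\mathbb R^d$.

(b) $\int\operatorname{tr}(\{p,a\}\,d\mu)=0$ for every scalar $a\in C_c^1(O\times\mathbb R^d)$.

(c) $\langle cw,w\rangle\to\int\operatorname{tr}(c\,d\mu)$ for every matrix function $c\in C_c(O)$.

The supports of $a$ and $c$ are allowed to meet $\Gamma$.

*Proof.* For $\zeta\in C_c^\infty(O)$ we have $P(\zeta w)=h(\zeta f+A(D\zeta)w+\zeta g\sigma)$. By (2.1) and (2.2), for every $b\in\mathcal S$,
$$\|Pb(hD)\zeta w\|\le C\big(h+h^{1/2}\|g\|_\Gamma\big).\tag{3.1}$$

*(a)* By (3.1), $\langle cPb(hD)\zeta w,w\rangle\to0$ for every continuous matrix function $c$. By (2.2) and (2.3), the limit equals $\int\zeta b\operatorname{tr}(cp\,d\mu)$. This proves (a). By Lemma 5, the part of $\mu$ over $O$ is therefore carried by $\{|\xi|\le R\}$.

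*(b)* By a partition of unity, we may assume that $a$ is supported over a patch $U\Subset O$. Let $\beta,\zeta\in C_c^\infty(U)$ with $\zeta=1$ near $\operatorname{supp}\beta$. Let $b_\pm=\xi^\alpha m_\pm$, and put
$$T=\beta\,b_-(hD)\,\zeta .$$
Since $Tw\in C_c^\infty(U)$,
$$h^{-1}\langle[P,T]w,w\rangle=\langle Tw,f\rangle-\langle Tf,w\rangle+\langle Tw,g\rangle_\Gamma-\langle T(g\sigma),w\rangle.\tag{3.2}$$
The first two terms tend to zero. The last term is exactly zero, by (2.4).

For the third term, (2.4) shows that $Tw=\beta\,(b_--b_+)(hD)\zeta w$ on $\Gamma$. The Schwartz symbol $b=\langle\xi\rangle(b_--b_+)$ vanishes for $|\xi|\le R$. Applying (2.1), Lemma 5 and (3.1) in turn,
$$\|Tw\|_\Gamma\le Ch^{-1/2}\|b(hD)\zeta w\|\le Ch^{-1/2}\|Pb(hD)\zeta w\|\le C\big(h^{1/2}+\|g\|_\Gamma\big).$$
Thus (3.2) tends to zero.

On the other hand, (2.2) and $\beta\nabla\zeta=0$ give
$$\tfrac ih[P,T]=A(\nabla\beta)\,b_-(hD)+\beta\sum_j(\partial_jM)(\partial_jb_-)(hD)+o(1)_{L^2\to L^2}.$$
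By (2.3), the identity in (b) therefore holds for every symbol of the form $\beta(x)\xi^\alpha m_-(\xi)$.

For general $a$, choose $\beta\in C_c^\infty(U)$ with $\beta a=a$. Since $m_-\neq0$ on $\{|\xi|\le R\}$, there are polynomials $\pi_j(x,\xi)$ converging to $a/m_-$ in $C^1(\overline U\times\{|\xi|\le R\})$. Each $\beta\pi_jm_-$ is a finite sum of symbols already treated, and $\beta\pi_jm_-\to a$ in $C^1$ on that set. This proves (b).

*(c)* Let $\beta\in C_c^\infty(U)$ be real, where $U\Subset O$ is a patch, and put $z=\beta w$. Then $A(D)z=F+\beta g\sigma$ with $hF=Mz+O_{L^2}(h)$. Apply Lemma 7 with $r=\varepsilon h$ and multiply by $h$:
$$\limsup_{h\to0}\big|\langle Mz,z\rangle-\langle m_-(\varepsilon hD)Mz,z\rangle\big|\le C\varepsilon .$$
The second term converges to $\int m_-(\varepsilon\xi)\beta^2\operatorname{tr}(M\,d\mu)$. Letting $\varepsilon\to0$ gives
$$\langle Mz,z\rangle\to I_\beta:=\int\beta^2\operatorname{tr}(M\,d\mu).$$
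Choose a real $\chi\in C_c^\infty$ equal to $1$ on $\{|\xi|\le R\}$. Expanding and using (2.2) and (2.3),
$$\big\langle M(1-\chi(hD))z,(1-\chi(hD))z\big\rangle\to I_\beta-2I_\beta+I_\beta=0 .$$
By a partition of unity, $(1-\chi(hD))\zeta w\to0$ in $L^2$ for all $\zeta\in C_c^\infty(O)$. Taking $\zeta=1$ on $\operatorname{supp}c$, we obtain (c) from (2.2) and (2.3). ∎

The next estimate involves no boundary condition.

**Theorem 9.** Assume the following.

(i) For some real $a\in C^1(\mathbb R^{2d})$, the matrix $\{p,a\}$ is positive definite on $\ker p$ at every point of $\overline\Omega\times\mathbb R^d$.

(ii) For each $k>0$, the only $w\in L^2(\Omega)$ with $(A(D)-kM)w=0$ in $\mathbb R^d$ is $w=0$.

Then for each $k_0>0$ there is $C$ such that, for $k\ge k_0$, $w,f\in L^2(\Omega)$ and $g\in L^2(\Gamma)$,
$$(A(D)-kM)w=f+g\sigma\ \text{ in }\mathbb R^d\quad\Longrightarrow\quad\|w\|\le C\big(\|f\|+\|g\|_\Gamma\big).$$

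*Proof.* Otherwise there is a sequence with $\|w\|=1$, $\|f\|+\|g\|_\Gamma\to0$ and $k\to k_*\in[k_0,\infty]$.

Suppose $k_*=\infty$. Pass to a subsequence with a defect measure, and apply Theorem 8 with $h=1/k$ and $O=\mathbb R^d$. By (a) and (c), $\nu=\operatorname{tr}\mu$ is a compactly supported probability measure. Write $d\mu=W\,d\nu$, with $W\ge0$ and $\operatorname{tr}W=1$. By (a), the range of $W$ lies in $\ker p$ for $\nu$-almost every point. So $\operatorname{tr}(\{p,a\}W)>0$ $\nu$-almost everywhere. This contradicts (b), applied to $a$ cut off outside a neighbourhood of $\operatorname{supp}\nu$.

Suppose $k_*<\infty$. Every weak limit of $w$ solves the homogeneous equation, so $w\rightharpoonup0$ by (ii). Let $\beta$ be a real smooth cutoff supported in a patch, and put $z=\beta w$. Then $A(D)z=F+\beta g\sigma$, where
$$F=kMz+\beta f-iA(\nabla\beta)w$$
is bounded in $L^2$. Since $A(\nabla\beta)$ is Hermitian, $\operatorname{Re}\langle F,z\rangle=k\langle Mz,z\rangle+o(1)$.

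Now $\widehat z\to0$ pointwise and boundedly, so $\|m_-(rD)^*z\|\to0$ for fixed $r$. Lemma 7 gives $\limsup k\langle Mz,z\rangle\le Cr$ for every $r\in(0,1]$. Hence $z\to0$. A partition of unity gives $w\to0$, a contradiction. ∎

## 4. The impedance problem

### 4.1 Proof of Theorem 1

Take
$$A(\xi)=\begin{pmatrix}0&B(\xi)^T\\B(\xi)&0\end{pmatrix},\qquad M=\begin{pmatrix}\rho&0\\0&\kappa^{-1}\end{pmatrix}.$$
The rank of $A(\xi)$ is twice that of $B(\xi)$, so it is constant.

Put $\iota v=(v,\kappa B(\xi)v)$. Then $p\iota v=(\ell v,0)$, $\ker p=\iota\ker\ell$ and $\ell=\iota^Tp\iota$. Differentiating the last identity shows that, for $v\in\ker\ell$,
$$\{\ell,a\}v\cdot\overline v=\{p,a\}\iota v\cdot\overline{\iota v}.$$
So (NT) gives hypothesis (i) of Theorem 9. Eliminating the second component of $w$ shows that (UC) gives hypothesis (ii).

*The estimate.* Let $u$ solve (1.3), and let $w$ be the zero extension of $(|k|u,-i\kappa Bu)$. Using smooth test functions in (1.3) and (1.2), we find
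$$(A(D)-|k|M)w=\begin{pmatrix}f\\0\end{pmatrix}+\begin{pmatrix}B(n)^T(g+ik\vartheta\gamma u)\\ i|k|\gamma u\end{pmatrix}\sigma\quad\text{in }\mathbb R^d.\tag{4.1}$$
Theorem 9 yields
$$\|u\|_k\le C\big(\|f\|+\|g\|_\Gamma+|k|\|\gamma u\|_\Gamma\big).$$
The imaginary part of (1.3) with $\varphi=u$ gives
$$k^2\|\gamma u\|_\Gamma^2\le C\big(\|f\|\,\|u\|_k+\|g\|_\Gamma^2\big).\tag{4.2}$$
These two estimates and Young's inequality prove (1.4), and hence uniqueness.

*Existence and the inf-sup constant.* Give $V$ the norm $N(u)=\|u\|_k+|k|^{1/2}\|\gamma u\|_\Gamma$, with dual norm $N^*$. The form $\Phi_k^+=\Phi_k+2k^2\langle\rho\,\cdot,\cdot\rangle$ satisfies $|\Phi_k^+(u,u)|\ge cN(u)^2$.

Given $u\in V$, the Lax–Milgram lemma provides $u_0\in V$ with $\Phi_k^+(u_0,\cdot)=\Phi_k(u,\cdot)$ and $N(u_0)\le CN^*(\Phi_k(u,\cdot))$. Then $u-u_0$ solves (1.3) with $f=2k^2\rho u_0$ and $g=0$. By (1.4), $N(u-u_0)\le C|k|N(u_0)$. Hence
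$$N(u)\le C|k|\,N^*(\Phi_k(u,\cdot)).$$
The adjoint form is $\Phi_{-k}$, which obeys the same bound. So $u\mapsto\Phi_k(u,\cdot)$ is an isomorphism, with inf-sup constant at least $c/|k|$. ∎

### 4.2 Verifying the hypotheses

*Constant coefficients.* Take $a=x\cdot\xi$. Then $\{\ell,a\}=2B(\xi)^T\kappa B(\xi)$, which acts as $2\rho$ on $\ker\ell$. This gives (NT). The polynomial $\det(B(\xi)^T\kappa B(\xi)-k^2\rho)$ is nonzero at $\xi=0$, and hence almost everywhere. Taking Fourier transforms gives (UC).

*Variable coefficients.* Condition (UC) follows from unique continuation for Lipschitz coefficients: a solution on a connected open set that vanishes on a nonempty open subset vanishes identically. This holds for the Helmholtz equation [Hö, §17.2] and for Maxwell's equations [NW].

For the Helmholtz equation, let $\Sigma=\{\ell=0,\ x\in\overline\Omega\}$, and let $H_\ell=\{\ell,\cdot\}$, a continuous vector field. Suppose that, for some $t_0$, no integral curve of $H_\ell$ stays in $\Sigma$ for time $t_0$. We check (NT) by a standard duality argument.

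If (NT) failed, the space $\{H_\ell a|_\Sigma:a\in C^1(\mathbb R^{2d};\mathbb R)\}$ would miss the open cone of positive functions in $C(\Sigma)$. The Hahn–Banach theorem would then give a probability measure $\nu$ on $\Sigma$ with $\int H_\ell a\,d\nu=0$ for all $a$. By the superposition principle [AGS, Theorem 8.2.1], such a $\nu$ is the time-$t$ marginal, for every $t\in[0,t_0]$, of a probability measure on integral curves of $H_\ell$. Almost every such curve lies in $\Sigma$ at all rational times, and so at all times. This is a contradiction.

### 4.3 Proof of Corollary 4

Let $u$ solve the constant-coefficient Helmholtz impedance problem with $f=0$, and put $T_kg=u|_\Gamma$. The Rellich–Nečas inequality ([Mc, Theorem 4.24], with the dependence on $k$ as in [Sp]) states that
$$\|\nabla_\Gamma u\|_\Gamma\le C\big(\|\partial_nu\|_\Gamma+k\|u\|_\Gamma+\|u\|_k\big).$$
By Theorem 1, $T_k:L^2(\Gamma)\to H_k^1(\Gamma)$ is therefore uniformly bounded. The estimate now follows from the identity $(A_k')^{-1}=I-(\Lambda_k-ik)T_k$ [CGLS, Theorem 2.33]. For the two classes named in the corollary, $\Lambda_k:H_k^1(\Gamma)\to L^2(\Gamma)$ is uniformly bounded by [BSW, Theorem 1.4]. ∎

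## 5. Proof of Theorem 2

**The generator.** Let $\mathcal H$ be $L^2(\Omega)$ with the energy norm. The domain of $\mathcal G$ consists of the $X=(v,q)$ with $v\in V$ for which some $F\in L^2(\Omega)$ satisfies
$$\langle F,\varphi\rangle=-\langle q,B\varphi\rangle+\langle\vartheta\gamma v,\gamma\varphi\rangle_\Gamma\qquad(\varphi\in V).\tag{5.1}$$
Set $\mathcal GX=-(\rho^{-1}F,\kappa Bv)$. Problem (1.5) means $\partial_tX=\mathcal GX$. We have
$$\operatorname{Re}\langle\mathcal GX,X\rangle_{\mathcal H}=-\langle\vartheta\gamma v,\gamma v\rangle_\Gamma.\tag{5.2}$$
The equation $(1-\mathcal G)X=(f_1,f_2)$ is solved by $q=f_2-\kappa Bv$, where $v$ is the Lax–Milgram solution of
$$\langle\rho v,\varphi\rangle+\langle\kappa Bv,B\varphi\rangle+\langle\vartheta\gamma v,\gamma\varphi\rangle_\Gamma=\langle\rho f_1,\varphi\rangle+\langle f_2,B\varphi\rangle .$$
By the Lumer–Phillips theorem, $\mathcal G$ generates a contraction semigroup.

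**The space $\mathcal H_0$ is closed and invariant.** The gradient and symmetric gradient have closed range on $H^1$, by the Poincaré and Korn inequalities. The corresponding divergences map $H^1$ onto $L^2$, as one sees by solving $B^TBy=f$ in a larger ball. The space $\operatorname{curl}H^1$ consists of the divergence-free fields with zero flux through each component of $\Gamma$ [GR, Theorem I.3.4]. So $\mathcal H_0$ is closed.

If $(v,q)\perp\mathcal H_0$, then (1.2) shows that $v\in V$, with $Bv=0$ and $\gamma v=0$. Also $\langle q,B\varphi\rangle=0$ for $\varphi\in H^1(\Omega)$. This extends to $\varphi\in V$, because smooth functions are dense for the norm $\|\varphi\|+\|B\varphi\|$. Indeed, for cutoffs $\beta,\zeta$ in a patch with $\zeta=1$ near $\operatorname{supp}\beta$, (2.4) gives $\zeta m_-(rD)(\beta\varphi)\to\beta\varphi$ in that norm as $r\to0$.

Hence $\mathcal H_0^\perp\subset\ker\mathcal G$. A vector fixed by a Hilbert space contraction is also fixed by its adjoint, so $\mathcal H_0$ is invariant.

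We now prove
$$\|X\|\le C\|(\mathcal G+ik)X\|\qquad(k\in\mathbb R,\ X\in D(\mathcal G)\cap\mathcal H_0).\tag{5.3}$$

**Small $k$.** By the open mapping theorem, $\rho v=B^T\psi$ and $\kappa^{-1}q=B\varphi$ with $\|\psi\|_{H^1}+\|\varphi\|_{H^1}\le C\|X\|$. By (1.2) and (5.1),
$$\|X\|_{\mathcal H}^2=\langle v,B^T\psi\rangle+\langle q,B\varphi\rangle\le C\big(\|\mathcal GX\|+\|\gamma v\|_\Gamma\big)\|X\|.$$
By (5.2), $\|\gamma v\|_\Gamma^2\le C\|\mathcal GX\|\|X\|$. So $\|X\|\le C\|\mathcal GX\|$. This gives (5.3) for $|k|\le k_0$, with some $k_0>0$.

**The range $|k|\ge k_0$.** Write $(\mathcal G+ik)X=-Y$ with $Y=(f_1,f_2)$. Then $ikq=\kappa Bv-f_2$, and (5.1) becomes
$$\Phi_k(v,\varphi)=\langle f_2,B\varphi\rangle-ik\langle\rho f_1,\varphi\rangle\qquad(\varphi\in V).\tag{5.4}$$
By Theorem 1 there is $\varphi$ with $\Phi_{-k}(\varphi,\cdot)=\langle v,\cdot\rangle$ and $\|\varphi\|_k\le C\|v\|$. Thus $\|v\|^2=\Phi_k(v,\varphi)\le C\|Y\|\|v\|$, and so $\|v\|\le C\|Y\|$.

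The real part of (5.4) with $\varphi=v$ now gives $\|Bv\|\le C|k|\|Y\|$. Hence $\|q\|\le C\|Y\|$, which proves (5.3).

**Conclusion.** The spectrum of $\mathcal G|_{\mathcal H_0}$ lies in the closed left half-plane, and boundary points of the spectrum are approximate eigenvalues. By (5.3), the resolvent therefore exists and is uniformly bounded on $i\mathbb R$. The Gearhart–Prüss theorem [Pr] states that a contraction semigroup on a Hilbert space with this property decays exponentially. ∎

## 6. Proof of Theorem 3

For a smooth real vector field $Z$, put
$$\mathcal R_Z(v)=\int_\Omega\Big(2\operatorname{Re}\sum_{i,j}\partial_iZ_j\,\partial_iv\,\overline{\partial_jv}+(\operatorname{div}Z)\big(k^2|v|^2-|\nabla v|^2\big)\Big)dx .$$
On a Lipschitz domain, every $v\in\mathcal D$ has $\partial_nv\in L^2(\Gamma)$ and satisfies Rellich's identity ([Mc, Theorem 4.24], [MoS, Appendix A]):
$$\int_\Gamma(Z\cdot n)|\partial_nv|^2d\sigma=\mathcal R_Z(v)+2\operatorname{Re}\big\langle(\Delta+k^2)v,Z\cdot\nabla v\big\rangle.\tag{6.1}$$
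Fix a smooth field $Z_0$ with $Z_0\cdot n\ge1$ a.e., and a compact observing set $S\subset\Gamma_1$. By complex conjugation it suffices to consider $k>0$.

Suppose that (1.4) fails on $V_0$ along a sequence $k\to\infty$. In view of (4.2), we may assume
$$\|u\|_k=1,\qquad\|f\|+\|g\|_\Gamma\to0,\qquad k\|u\|_\Gamma\to0 .$$

**Step 1: transport through $\Gamma_1$.** Equation (4.1) holds for $w=(ku,-i\nabla u)$ in the open set $O=\mathbb R^d\setminus(\Gamma\setminus\Gamma_1)$. Pass to a subsequence with a defect measure. By Theorem 8(a), over $O$ this measure is $\frac12(1,\xi)\otimes(1,\xi)\,\nu$, where $\nu$ is a scalar measure carried by $\{|\xi|=1\}$. For $Z\in C_c^\infty(O;\mathbb R^d)$, part (c) and then part (b) with $a=Z\cdot\xi$, cut off at large $\xi$, give
$$\mathcal R_Z(u)\to\int\sum_{i,j}\partial_iZ_j\,\xi_i\xi_j\,d\nu=0.\tag{6.2}$$

**Step 2: comparison with a Dirichlet solution.** We use a damped auxiliary problem, as in [BSW], and a duality argument in the spirit of [LLT]. Let $v\in\mathcal D$ solve
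$$(\Delta+k^2+ik)v=(\Delta+k^2+ik)u,$$
and put $z=u-v$. Let $\varphi\in\mathcal D$ solve $(\Delta+k^2-ik)\varphi=z$.

Pairing this equation with $\varphi$ gives $\|\varphi\|_k\le C\|z\|$. Then (6.1) with $Z_0$ gives $\|\partial_n\varphi\|_\Gamma\le C\|z\|$. Green's formula gives $\|z\|^2=\langle u,\partial_n\varphi\rangle_\Gamma$. Hence
$$k\|z\|\le Ck\|u\|_\Gamma\to0,\qquad(\Delta+k^2)v=-f+ikz\to0\ \text{ in }L^2 .$$
The equations for $u$ and $v$ show that $\langle\nabla y,\nabla y'\rangle-k^2\langle y,y'\rangle\to0$ for $(y,y')=(u,u)$, $(u,v)$ and $(v,v)$. Therefore $\|\nabla z\|^2=k^2\|z\|^2+o(1)$, and $\|u-v\|_k\to0$.

**Step 3: contradiction.** Take $Z=\zeta Z_0$, with $0\le\zeta\in C_c^\infty(O)$ and $\zeta=1$ on $S$. By (6.2) and Step 2, $\mathcal R_Z(v)\to0$. By (6.1), $\|\partial_nv\|_{L^2(S)}\to0$. Then (1.6) gives $\|v\|_k\to0$, contradicting $\|u\|_k=1$.

**Bounded $k$.** A solution with zero data vanishes on $\Gamma$, by (4.2). Its zero extension solves the Helmholtz equation across $\Gamma_1$, so it vanishes by analyticity. The Fredholm alternative and continuity in $k$ give (1.4) on compact subsets of $(0,\infty)$.

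**The remaining assertions.** The inf-sup argument of §4.1 applies to $V_0$ unchanged. So does §5: the space $\nabla V_0$ is closed by Poincaré's inequality, its orthogonal complement gives stationary states by (5.1), and in the small-$k$ step we choose $\varphi\in V_0$.

For $Z=x-x_0$ and $v\in\mathcal D$, we have
$$\mathcal R_Z(v)=2\|\nabla v\|^2+d\big(k^2\|v\|^2-\|\nabla v\|^2\big),\qquad k^2\|v\|^2-\|\nabla v\|^2=\langle(\Delta+k^2)v,v\rangle .$$
So (6.1) implies (1.6) whenever $Z\cdot n\le0$ a.e. outside $S$.

Finally, every $v\in\mathcal D$ solves (1.3) on $V_0$ with $f=-(\Delta+k^2)v$ and $g=\mathbf 1_{\Gamma_1}(\partial_nv)n$. This proves the converse. ∎

## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, Birkhäuser, 2005.

[BG] D. L. Brown, D. Gallistl, Multiscale sub-grid correction method for time-harmonic high-frequency elastodynamics with wavenumber explicit bounds, arXiv:1608.04243.

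[BLR] C. Bardos, G. Lebeau, J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, *SIAM J. Control Optim.* 30 (1992).

[BSW] D. Baskin, E. A. Spence, J. Wunsch, Sharp high-frequency estimates for the Helmholtz equation and applications to boundary integral equations, *SIAM J. Math. Anal.* 48 (2016).

[Bu] N. Burq, Semi-classical estimates for the resolvent in nontrapping geometries, *IMRN* (2002).

[CF] P. Cummings, X. Feng, Sharp regularity coefficient estimates for complex-valued acoustic and elastic Helmholtz equations, *Math. Models Methods Appl. Sci.* 16 (2006).

[CGLS] S. N. Chandler-Wilde, I. G. Graham, S. Langdon, E. A. Spence, Numerical-asymptotic boundary integral methods in high-frequency acoustic scattering, *Acta Numerica* 21 (2012).

[CMM] R. Coifman, A. McIntosh, Y. Meyer, L'intégrale de Cauchy définit un opérateur borné sur $L^2$ pour les courbes lipschitziennes, *Ann. of Math.* 116 (1982).

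[CMS] T. Chaumont-Frelet, A. Moiola, E. A. Spence, Explicit bounds for the high-frequency time-harmonic Maxwell equations in heterogeneous media, arXiv:2301.07092.

[CN] T. Chaumont-Frelet, S. Nicaise, Frequency-explicit stability estimates for time-harmonic elastodynamic problems in nearly incompressible materials, arXiv:2403.07415.

[CR] P. Cornilleau, L. Robbiano, Exponential stabilization of waves for the Zaremba boundary condition, 2021.

[CSGS] S. N. Chandler-Wilde, E. A. Spence, A. Gibbs, V. P. Smyshlyaev, High-frequency bounds for the Helmholtz equation under parabolic trapping and applications in numerical analysis, *SIAM J. Math. Anal.* 52 (2020).

[Da] G. David, *Wavelets and Singular Integrals on Curves and Surfaces*, Lecture Notes in Math. 1465, Springer, 1991.

[EM] S. Esterhazy, J. M. Melenk, On stability of discretizations of the Helmholtz equation, in *Numerical Analysis of Multiscale Problems*, Springer, 2012.

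[GLS] J. Galkowski, D. Lafontaine, E. A. Spence, Local absorbing boundary conditions on fixed domains give order-one errors for high-frequency waves, arXiv:2101.02154.

[GMMP] P. Gérard, P. Markowich, N. Mauser, F. Poupaud, Homogenization limits and Wigner transforms, *Comm. Pure Appl. Math.* 50 (1997).

[GR] V. Girault, P.-A. Raviart, *Finite Element Methods for Navier–Stokes Equations*, Springer, 1986.

[HMP] R. Hiptmair, A. Moiola, I. Perugia, Stability results for the time-harmonic Maxwell equations with impedance boundary conditions, *Math. Models Methods Appl. Sci.* 21 (2011).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[KZ] V. Komornik, E. Zuazua, A direct method for the boundary stabilization of the wave equation, *J. Math. Pures Appl.* 69 (1990).

[LLT] I. Lasiecka, J.-L. Lions, R. Triggiani, Nonhomogeneous boundary value problems for second order hyperbolic operators, *J. Math. Pures Appl.* 65 (1986).

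[LT] I. Lasiecka, R. Triggiani, Uniform stabilization of the wave equation with Dirichlet or Neumann feedback control without geometrical conditions, *Appl. Math. Optim.* 25 (1992).

[Mc] W. McLean, *Strongly Elliptic Systems and Boundary Integral Equations*, Cambridge, 2000.

[Me] J. M. Melenk, *On Generalized Finite Element Methods*, PhD thesis, Maryland, 1995.

[Mi] L. Miller, Refraction of high-frequency waves density by sharp interfaces and semiclassical measures at the boundary, *J. Math. Pures Appl.* 79 (2000).

[MoS] A. Moiola, E. A. Spence, Is the Helmholtz equation really sign-indefinite?, *SIAM Review* 56 (2014).

[MS] J. M. Melenk, S. A. Sauter, Wavenumber-explicit $hp$-FEM analysis for Maxwell's equations with impedance boundary conditions, arXiv:2201.02602.

[NW] T. Nguyen, J.-N. Wang, Quantitative uniqueness estimate for the Maxwell system with Lipschitz anisotropic media, *Proc. Amer. Math. Soc.* 140 (2012).

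[Ph] K. D. Phung, Contrôle et stabilisation d'ondes électromagnétiques, *ESAIM Control Optim. Calc. Var.* 5 (2000).

[Pr] J. Prüss, On the spectrum of $C_0$-semigroups, *Trans. Amer. Math. Soc.* 284 (1984).

[Sp] E. A. Spence, Wavenumber-explicit bounds in time-harmonic acoustic scattering, *SIAM J. Math. Anal.* 46 (2014).

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.

[SW] N. Skrepek, M. Waurick, Semi-uniform stabilization of anisotropic Maxwell's equations via boundary feedback on split boundary, arXiv:2310.12123.
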